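# On Atiyah's question for rationally acyclic coverings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every positive real number is the third $L^2$-Betti number of a group which acts freely and cocompactly on a rationally acyclic 3-complex. Hence groups of type FP over $\mathbb Q$ can have irrational $L^2$-Betti numbers. The main step embeds every countable group of rational cohomological dimension two into a group of type FP over $\mathbb Q$ of the same dimension.

MSC-numbers: 20J05, 20F65, 57M07

## Sur la question d'Atiyah pour les revêtements rationnellement acycliques

**Résumé.** Tout réel strictement positif est le troisième nombre de Betti $L^2$ d'un groupe agissant librement et cocompactement sur un complexe rationnellement acyclique de dimension 3.

### Version française abrégée

On sait que les nombres de Betti $L^2$ d'un revêtement galoisien d'un complexe fini peuvent être irrationnels. Nous demandons en outre que le revêtement ait l'homologie rationnelle d'un point. Ces nombres sont alors des invariants du groupe de revêtement, qui est de type FP sur $\mathbb Q$.

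**Théorème.** *Pour tout réel $r>0$, il existe un groupe $\Pi$ agissant librement et cocompactement sur un complexe rationnellement acyclique de dimension 3, avec $b_3^{(2)}(\Pi)=r$ et $b_2^{(2)}(\Pi)\in r+\mathbb Z$.*

On réalise d'abord $r$ comme dimension d'un noyau, pour une extension centrale d'un groupe d'allumeur de réverbères. On plonge ensuite ce groupe dans un groupe de type FP sur $\mathbb Q$ et de dimension rationnelle 2. Un produit semi-direct avec un groupe d'Artin à angles droits transforme enfin le noyau en homologie $L^2$ du groupe.

---

Let $W$ be a regular covering of a finite connected CW-complex, with deck group $\Pi$. Its $L^2$-Betti numbers $b_p^{(2)}(W)$ are the von Neumann dimensions of the reduced homology of the square-summable cellular chains. Their alternating sum is the integer $\chi(W/\Pi)$. Atiyah [At] asked whether the individual terms are rational.

Suppose that $W$ is *rationally acyclic*, that is, it has the rational homology of a point. Then $C_*(W;\mathbb Q)$ is a finite resolution of $\mathbb Q$ by finitely generated free $\mathbb Q\Pi$-modules. So $\Pi$ is of type FP over $\mathbb Q$, its rational cohomological dimension $\operatorname{cd}_{\mathbb Q}\Pi$ is finite, and $b_p^{(2)}(W)=b_p^{(2)}(\Pi)$. We consider Atiyah's question in this setting.

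**1 Question.** *Are the $L^2$-Betti numbers of a group of type FP over $\mathbb Q$ rational?*

For arbitrary coverings, the spectrum of the lamplighter group [GZ, DS] first led to unexpected denominators [GLSZ]. Irrational values were then found by Austin [Au], Grabowski [G1, G2] and Pichot–Schick–Żuk [PSZ]. These are dimensions of kernels of matrices over group rings, and the coverings built from them are not rationally acyclic. For the Betti numbers of groups, Fournier-Facio and Sauer [FS] record as open, following [G1, Question 4], whether $b_n^{(2)}$ can be irrational for a group of type $\mathrm{FP}_{n+1}$ over $\mathbb Q$. Question 1 asks this under the further requirement of finite dimension. On the positive side, rationality has recently been proved for subgroups of hyperbolic groups [BMM].

The answer to Question 1 is negative.

**2 Theorem.** *For every real $r>0$ there is a group $\Pi$ acting freely and cocompactly on a rationally acyclic 3-dimensional CW-complex, such that*
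$$b_0^{(2)}(\Pi)=b_1^{(2)}(\Pi)=0,\qquad b_2^{(2)}(\Pi)\in r+\mathbb Z,\qquad b_3^{(2)}(\Pi)=r .$$

The group $\Pi$ is finitely generated but not finitely presented, so the covering is not a universal covering.

The difficulty is to fit finite subgroups of unbounded order into a group with a finite resolution. Leary [L2] embeds every countable group into a group of type $\mathrm{FP}_2$. The group of type $\mathrm F_\infty$ in [O] contains all finitely presented groups, and therefore has infinite dimension. Sapir's embedding [S] preserves dimension two, but applies only to torsion-free groups. We use the following instead.

**3 Theorem.** *There is a finite 2-complex $Z$ such that every countable group $G$ with $\operatorname{cd}_{\mathbb Q}G\le 2$ embeds into the deck group of a rationally acyclic regular covering of $Z$.*

We begin with the matrices. They act on row vectors from the right. We use without further mention that the dimension of a kernel does not change on passing to a larger group, and the other basic properties of $L^2$-Betti numbers in [Lü].

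The computation below is a decomposition into finite intervals, as in [DS]. Encoding a set of integers in the group goes back to [Au, G1, PSZ], and the central extensions are of the kind introduced by P. Hall [Ha].

**4 Proposition.** *For every $r>0$ there are a countable group $G$ with $\operatorname{cd}_{\mathbb Q}G\le2$ and a matrix $A$ over $\mathbb ZG$ with $\dim_G\ker A=r$.*

*Proof.* Fix $I\subseteq\{1,2,\dots\}$ and $k\ge1$. Let $V$ be the $\mathbb F_2$-vector space with basis $(e_i)_{i\in\mathbb Z}$. Define a bilinear form by $\beta(e_i,e_j)=1$ if $i-j\in I$, and $\beta(e_i,e_j)=0$ otherwise. Let $H$ be the group $\mathbb F_2\times V$ with
$$(\epsilon,v)(\epsilon',v')=(\epsilon+\epsilon'+\beta(v,v'),\,v+v').$$
The elements $b_i=(0,e_i)$ are involutions. For $n\ge1$, the group $\langle b_i,b_{i+n}\rangle$ has order 8 if $n\in I$, and order 4 otherwise. Put
$$L=\Bigl(\bigoplus_{i\in\mathbb Z}\langle a_i\mid a_i^2\rangle\Bigr)\times H\times\langle c\mid c^k\rangle,\qquad G=L\rtimes\langle t\rangle,$$
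where conjugation $x\mapsto txt^{-1}$ raises all indices by one and fixes $c$. Since $L$ is countable and locally finite, $\operatorname{cd}_{\mathbb Q}L\le1$. Hence $\operatorname{cd}_{\mathbb Q}G\le2$. Consider the row
$$A=\bigl((1-t^{-1})(1+a_0),\ \ (1-a_0)(1-b_0),\ \ t^{-1}(1-a_0)(1-b_0),\ \ 1-c\bigr).$$

Write $\xi\in l^2(G)$ as $\sum_i\xi_it^i$ with $\xi_i\in l^2(L)$. The Fourier transform in the $a_i$ turns $\xi_i$ into a function of $\omega\in\{\pm1\}^{\mathbb Z}$ with values in $l^2(H\times\langle c\rangle)$. The equation $\xi A=0$ says that, for almost every $\omega$ and all $i$:

- $\xi_i=\xi_{i+1}$ if $\omega_i=1$;
- $\xi_i$ and $\xi_{i+1}$ are fixed by $b_i$ if $\omega_i=-1$;
- $\xi_i$ is fixed by $c$.

Almost surely the indices with $\omega_i=-1$ cut $\mathbb Z$ into finite intervals. If $i$ and $i+n$ are consecutive such indices, the conditions on the interval $\{i+1,\dots,i+n\}$ say that $\xi_{i+1}=\dots=\xi_{i+n}$ is fixed by the finite group $K=\langle b_i,b_{i+n},c\rangle$. The orthogonal projection onto these solutions has diagonal entries $1/(n|K|)$. The probability that $0$ lies in an interval with $n$ elements is $n2^{-n-1}$. Therefore
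$$\dim_G\ker A=\sum_{n\notin I}\frac{2^{-n-1}}{4k}+\sum_{n\in I}\frac{2^{-n-1}}{8k}=\frac1{8k}-\frac1{16k}\sum_{n\in I}2^{-n},$$
where all sums are over $n\ge1$. As $I$ varies, these values fill $[\frac1{16k},\frac1{8k}]$. Taking block sums of copies of $A$ and varying $k$ gives every $r>0$. ∎

To prove Theorem 3 we need some terminology. A connected CW-complex $X$, together with a surjection $\pi_1(X)\to G$, is a *rational model* for $G$ if the corresponding covering is rationally acyclic. This property is invariant under homotopy equivalence. A presentation is a rational model if its 2-complex is one.

Equivalently, let $N$ be the kernel of the map to $G$ from the free group on the generators. The presentation is a rational model exactly when the classes of its relators form a $\mathbb QG$-basis of $N/[N,N]\otimes\mathbb Q$. *The relators need not generate $N$ as a normal subgroup.* Thus one presentation can be a rational model for many groups.

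**5 Lemma.** *(a) A wedge of rational models is a rational model for the free product.*

*(b) Let $X$ and $X_j$ $(j\in J)$ be rational models for $G$ and $G_j$. Let $\iota_j,\kappa_j\colon X_j\to X$ be pointed cellular maps which induce injective homomorphisms $G_j\to G$. Attach the cylinders $X_j\times[0,1]$ to $X$ by $\iota_j$ and $\kappa_j$. The result is a rational model for the corresponding multiple HNN-extension of $G$.*

*Proof.* Vertex and edge groups embed into the fundamental group of a graph of groups. Hence, in both cases, the covering is a tree of spaces over the Bass–Serre tree, with rationally acyclic vertex and edge spaces. By Mayer–Vietoris it has the rational homology of the tree. ∎

**6 Lemma.** *If $G$ is countable and $\operatorname{cd}_{\mathbb Q}G\le2$, then for some $T\subseteq\mathbb Z^3$ the presentation*
$$\langle g_i\ (i\in\mathbb Z)\mid g_ig_jg_k^{-1}\ ((i,j,k)\in T)\rangle$$
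*is a rational model for $G$.*

*Proof.* Choose a countable generating set. The module $N/[N,N]\otimes\mathbb Q$ is the kernel of the first differential of the Cayley graph. It is countably generated, and it is projective because $\operatorname{cd}_{\mathbb Q}G\le2$. Add a countably infinite set of generators mapping to $1$. This adds a free summand of infinite rank, so the module becomes free by the Eilenberg swindle. Every basis element has a non-zero integer multiple which is represented by a word in $N$. Taking these words as relators gives a countable 2-dimensional rational model.

Triangulate this model, order its vertices and choose a maximal tree. Take the edges as generators. Each triangle gives a relator $g_ig_jg_k^{-1}$, and for each edge $g_i$ of the tree we take the relator $g_ig_ig_i^{-1}$. The triples obtained are distinct. The complex of this presentation is homotopy equivalent to the triangulated complex with the tree collapsed. ∎

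Let $\Phi$ be the free group on $f_1,f_2,f_3$. We call a presentation *uniform* if it has the following form.

- The generators form finitely many families $(e_\psi)_{\psi\in\Phi_e}$, each indexed by a finitely generated free group $\Phi_e$.
- The relators form finitely many families $(R_\varphi)_{\varphi\in\Phi}$. In each of them, $R_\varphi$ is a non-empty product of letters $e_{\alpha(\varphi)}^{\pm1}$. The length of the product is independent of $\varphi$, and so are, at each position, the family $e$, the sign and the homomorphism $\alpha\colon\Phi\to\Phi_e$.

We do not assume that $\Phi$ acts on a group for which such a presentation is a model.

Let $\alpha_1,\alpha_2,\alpha_3\colon\Phi\to\mathbb Z$ be the exponent sums, and put $w_\varphi=g_{\alpha_1(\varphi)}\,g_{\alpha_2(\varphi)}\,g_{\alpha_3(\varphi)}^{-1}$. Let $\mathcal U$ be the uniform presentation with generators $g_i$ $(i\in\mathbb Z)$ and $p_\varphi,q_\varphi,y_\varphi$ $(\varphi\in\Phi)$, and relators
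$$\rho_\varphi=(q_\varphi^{-1}p_\varphi q_\varphi)^{-1}\,p_\varphi\,(q_\varphi^{-1}p_\varphi q_\varphi)\,p_\varphi^{-2},\qquad \sigma_\varphi=y_\varphi^{-1}p_\varphi y_\varphi\,w_\varphi^{-1}p_\varphi^{-1}.$$
Here $\rho_\varphi$ is the relator of Baumslag's group [B1].

The pair $\rho_\varphi,\sigma_\varphi$ is a switch. If $p_\varphi$ is mapped to $1$ it imposes the relation $w_\varphi$, and otherwise it places no condition on the $g_i$. The idea of making infinitely many independent choices which homology cannot detect is Leary's [L1], building on Bestvina–Brady [BB].

**7 Lemma.** *Every countable group $G$ with $\operatorname{cd}_{\mathbb Q}G\le2$ embeds into a group for which $\mathcal U$ is a rational model.*

*Proof.* Take $T$ from Lemma 6 and put $S=\{f_1^if_2^jf_3^k\mid (i,j,k)\in T\}$. Let $G_1$ be the free product of $G$ and the free group on the $q_\varphi,y_\varphi$ with $\varphi\in S$. Map $p_\varphi$ to $1$ for $\varphi\in S$. By Lemma 5(a),
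$$\langle g_i,\ p_\varphi,q_\varphi,y_\varphi\ (\varphi\in S)\mid p_\varphi,\ w_\varphi\ (\varphi\in S)\rangle$$
is a rational model for $G_1$. In its relation module we have
$$[\rho_\varphi]=-[p_\varphi],\qquad [\sigma_\varphi]=-[w_\varphi]+(y_\varphi^{-1}-1)[p_\varphi].$$
This is an invertible change of basis. So we may replace the relators $p_\varphi,w_\varphi$ by $\rho_\varphi,\sigma_\varphi$ for all $\varphi\in S$.

For $\varphi\notin S$ let $B_\varphi=\langle p_\varphi,q_\varphi\mid\rho_\varphi\rangle$. This group arises from the infinite cyclic group $\langle p_\varphi\rangle$ by two HNN-extensions along infinite cyclic subgroups: first adjoin $h$ with $h^{-1}p_\varphi h=p_\varphi^2$, then adjoin $q_\varphi$ with $q_\varphi^{-1}p_\varphi q_\varphi=h$. Hence $p_\varphi$ has infinite order. By Lemma 5(b), after eliminating $h$, the given presentation is a rational model for $B_\varphi$.

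Let $G_2$ be the free product of $G_1$ and all $B_\varphi$ with $\varphi\notin S$. For these $\varphi$, both $p_\varphi$ and $p_\varphi w_\varphi$ have infinite order in $G_2$, whatever the element $w_\varphi\in G$ is. Adjoin stable letters $y_\varphi$ with $y_\varphi^{-1}p_\varphi y_\varphi=p_\varphi w_\varphi$. The resulting group contains $G$, and by Lemma 5 it has $\mathcal U$ as a rational model. ∎

Next we make the presentation finite. Stable letters which permute infinitely many relators are a classical device [Hi, B2], applied to the lamplighter group in [GLSZ]. Here shifting the indices need not define an automorphism of the group. We therefore cut the relators into triangles and shift each family of triangles separately.

**8 Proposition.** *For every uniform presentation $\mathcal P$ there is a finite 2-complex $Z$ with the following property. If $\mathcal P$ is a rational model for $E$, then $E$ embeds into a group $\Gamma$ for which $Z$ is a rational model.*

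*Proof. Step 1: triangles.* In the complex of $\mathcal P$, with vertex $o$, bisect every edge. Join the centre of each 2-cell to all corners and midpoints of its boundary polygon. Orient the half-edges away from $o$ and the new spokes away from the centres. Then identify all new vertices with $o$.

Up to homotopy, this adds one circle for each new vertex. By Lemma 5(a) we obtain a rational model for $E_1=E*F$, where $F$ is free on the new vertices. The retraction $E_1\to F$ sends an edge from a vertex $m$ to a vertex $m'$ to $m^{-1}m'$, where $o$ stands for $1$.

The new presentation is again uniform. Each of its relator families $\tau$ has the form
$$\tau_\varphi=u_\varphi\,\ell_{\alpha(\varphi)}\,v_\varphi^{-1}\qquad(\varphi\in\Phi),$$
where $u$ and $v$ are distinct families of spokes and $\ell$ is a family of half-edges. Write $n_\varphi$ for the relevant centres and $m_\psi$ for the relevant midpoints. The images in $F$ are
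$$u_\varphi\mapsto n_\varphi^{-1},\qquad \ell_\psi\mapsto m_\psi,\qquad v_\varphi\mapsto n_\varphi^{-1}m_{\alpha(\varphi)}.$$
Two facts follow.

1. Each family of generators freely generates a free subgroup of $E_1$.
2. The subgroup $E_\tau$ generated by the families $u,\ell,v$ is free on the $u_\varphi$ and the $\ell_\psi$. Thus $\langle u_\varphi,\ell_\psi,v_\varphi\mid\tau_\varphi\rangle$ is an aspherical presentation of $E_\tau$.

*Step 2: finitely many generators.* For every family $e$ and every element $f$ of a basis of $\Phi_e$, adjoin a stable letter $x_{e,f}$ with
$$x_{e,f}^{-1}\,e_\psi\,x_{e,f}=e_{\psi f}\qquad(\psi\in\Phi_e).$$
By (1) this is a multiple HNN-extension $E_2$ of $E_1$, and Lemma 5(b) supplies a rational model for it. Let $x_e(\psi)$ be the word obtained from $\psi$ by substituting $x_{e,f}$ for $f$. Then
$$e_\psi=x_e(\psi)^{-1}\,e_1\,x_e(\psi).\tag{$*$}$$

The new relators correspond to the edges of the Cayley trees of the groups $\Phi_e$. Working outwards from $1$, they cancel exactly the generators $e_\psi$ with $\psi\neq1$, and this cancellation is a homotopy equivalence. We obtain a rational model $X$ for $E_2$. It has the finitely many generators $e_1,x_{e,f}$, and its relators are the $\tau_\varphi$, rewritten by $(*)$.

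For each family $\tau$, let $X_\tau\subseteq X$ be the subcomplex formed by the edges $u_1,\ell_1,v_1$, the edges $x_{u,f},x_{\ell,f},x_{v,f}$, and the 2-cells $\tau_\varphi$ $(\varphi\in\Phi)$. By (2) and the same cancellation, $C_\tau=\pi_1(X_\tau)$ is the HNN-extension of $E_\tau$ by these stable letters, and $X_\tau$ is a rational model for $C_\tau$. All the associated subgroups of these stable letters lie in $E_\tau$. So a reduced word of $C_\tau$ remains reduced in $E_2$, and $C_\tau\to E_2$ is injective by Britton's lemma.

*Step 3: finitely many relators.* For $f\in\{f_1,f_2,f_3\}$, define an automorphism $\theta_{\tau,f}$ of the free group on the edges of $X_\tau$. It fixes the letters $x$, and it sends
$$u_1\mapsto u_f,\qquad \ell_1\mapsto\ell_{\alpha(f)},\qquad v_1\mapsto v_f.$$
By $(*)$ it sends $\tau_\varphi$ to $\tau_{f\varphi}$. It therefore induces an automorphism of $C_\tau$. This automorphism is realized by a cellular map $X_\tau\to X_\tau$ whose chain map takes the cell $\tau_\varphi$ to the cell $\tau_{f\varphi}$.

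For every pair $(\tau,f)$, attach $X_\tau\times[0,1]$ to $X$, at one end by the inclusion and at the other by $\theta_{\tau,f}$. By Lemma 5(b), the resulting 3-complex $X'$ is a rational model for an HNN-extension $\Gamma$ of $E_2$.

Let $Z\subseteq X'$ be obtained by deleting all 3-cells and all 2-cells $\tau_\varphi$ with $\varphi\ne1$. This is a finite 2-complex which contains the 1-skeleton of $X'$ and depends only on $\mathcal P$. The relative chain complex of $(X',Z)$ over $\mathbb Q\Gamma$ lies in degrees 3 and 2. For each $\tau$, its basis elements in degree 3 correspond to the edges $\{\varphi,f\varphi\}$ of the Cayley tree of $\Phi$, and those in degree 2 to the vertices other than $1$. The boundary of the 3-cell belonging to $\{\varphi,f\varphi\}$ is
$$\pm\gamma\,[\tau_{f\varphi}]\pm\gamma'\,[\tau_\varphi]\qquad\text{for some }\gamma,\gamma'\in\Gamma,$$
where $[\tau_1]=0$. Match each edge with its endpoint farther from $1$. With respect to distance from $1$, the boundary map is then triangular with units on the diagonal, so it is bijective. Hence $Z$ is a rational model for $\Gamma$. ∎

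Lemma 7, together with Proposition 8 for $\mathcal P=\mathcal U$, proves Theorem 3.

It remains to turn a kernel into homology of a group. As in [GLSZ], we first read the matrix as a list of attaching maps.

**9 Proposition.** *Let $X$ be a connected, free, cocompact $\Gamma$-CW-complex, and let $A$ be a matrix over $\mathbb Z\Gamma$. There are a connected flag 2-complex $Y$ with a cocompact $\Gamma$-action which is free on the simplices, and a $\Gamma$-map from $Y$ to the 1-skeleton of $X$, such that $b_2^{(2)}(Y)=\dim_\Gamma\ker A$.*

*Proof.* To the finite graph $X^{(1)}/\Gamma$ add one loop $\lambda_j$ for each column of $A$, and map these loops to $1\in\Gamma$. For each row of $A$, attach a 2-cell along a product of conjugates $\gamma\lambda_j^{\pm1}\gamma^{-1}$ spelling out that row, where the $\gamma$ are loops in $X^{(1)}/\Gamma$. Let $Y$ be the $\Gamma$-covering of this complex.

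The second differential of $Y$ is $A$, extended by zero columns. Collapsing the $\lambda_j$ makes every attaching loop null-homotopic in $X^{(1)}/\Gamma$. So there is a retraction of $Y/\Gamma$ onto this graph, and it lifts to the required $\Gamma$-map. Finally, triangulate $Y/\Gamma$ and subdivide barycentrically, which makes $Y$ flag. ∎

The last step uses a graph-wreath product [KM]. Its homology is computed by the rescaling argument which Davis and Leary [DL] use for Artin groups.

**10 Theorem.** *Let $\Gamma$ be an infinite group acting freely and cocompactly on a rationally acyclic 2-complex $X$, and let $A$ be a matrix over $\mathbb Z\Gamma$. Then there is a group $\Pi$, retracting onto $\Gamma$, which acts freely and cocompactly on a rationally acyclic complex $W$ of dimension at most 3 and satisfies*
$$b_0^{(2)}(\Pi)=b_1^{(2)}(\Pi)=0,\qquad b_3^{(2)}(\Pi)=\dim_\Gamma\ker A .$$

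*Proof.* Take $Y$ from Proposition 9. Let $R_Y$ be the right-angled Artin group generated by the vertices of $Y$, in which adjacent vertices commute. Put $\Pi=R_Y\rtimes\Gamma$.

Let $Q$ be the universal covering of the Salvetti complex of $R_Y$. It is a contractible cube complex: see [CD] for finite $Y$, and pass to a direct limit. Its vertices are the elements of $R_Y$, and its $(k+1)$-cubes are the pairs consisting of an element of $R_Y$ and a $k$-simplex of $Y$. The group $\Pi$ acts transitively on the vertices, with stabilizer $\Gamma$. On the cubes of positive dimension it acts freely, with finitely many orbits.

The link of the vertex $1$ has two vertices for each vertex of $Y$, and it maps simplicially and $\Gamma$-equivariantly onto $Y$. Composing with the map of Proposition 9 and using cellular approximation, we get a cellular $\Gamma$-map from this link to $X^{(1)}$.

Cut off a small neighbourhood of each vertex of $Q$. Along the exposed links, glue in the copies of $X$ which make up $X_\Pi=\Pi\times_\Gamma X$, using the translates of this map. We obtain a free cocompact $\Pi$-CW-complex $W$. Its cells are the cells of $X_\Pi$ and the truncated cubes of positive dimension.

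Collapsing each copy of $X$ gives a map $(W,X_\Pi)\to(Q,Q^{(0)})$. It is an isomorphism on relative chains, and $X_\Pi\to Q^{(0)}$ is a rational homology isomorphism. So $W$ is rationally acyclic.

The links are glued into $X^{(1)}$, so the boundary of a 3-cell of $W$ involves no 2-cell of $X_\Pi$. Hence $b_3^{(2)}(W)$ is the dimension of the kernel of the third differential of $Q$ on square-summable chains. For $k\geq0$ we have $C_{k+1}(Q)=\mathbb Z\Pi\otimes_\Gamma C_k(Y)$. For $k\ge1$ the differential is
$$\partial(g\otimes\sigma)=\sum_j(-1)^j\,g(v_j-1)\otimes\sigma_j,$$
where $\sigma=[v_0,\dots,v_k]$ and $\sigma_j$ is the face opposite $v_j$. The vertices of a simplex commute and $\Gamma$ permutes the simplices. So
$$D(g\otimes\sigma)=g\prod_{v\in\sigma}(v-1)\otimes\sigma$$
is a well-defined map of $\mathbb Z\Pi$-modules. It satisfies $D\partial=dD$, where $d$ is induced from the simplicial differential of $Y$.

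Each vertex $v$ has infinite order in $\Pi$, so multiplication by $v-1$ on $l^2(\Pi)$ is injective with dense image. The same is then true of $D$. Consequently the kernels of $\partial$ and $d$ have equal dimension, and
$$b_3^{(2)}(\Pi)=b_3^{(2)}(W)=b_2^{(2)}(Y)=\dim_\Gamma\ker A .$$

For a finite, connected, non-empty flag complex, the right-angled Artin group has $b_0^{(2)}=b_1^{(2)}=0$ [DL]. This vanishing passes to directed unions, and from a normal subgroup to the whole group [Lü, Theorem 7.2]. Since $Y$ is connected, it holds for $R_Y$ and hence for $\Pi$. ∎

Theorem 2 now follows. Take $G$ and $A$ from Proposition 4, embed $G$ into a group $\Gamma$ by Theorem 3, and apply Theorem 10. This gives $b_3^{(2)}(\Pi)=r$, and
$$b_2^{(2)}(\Pi)-b_3^{(2)}(\Pi)=\chi(W/\Pi)\in\mathbb Z.\qquad∎$$

**11 Remark.** Multiplying $\Pi$ by a free group of rank two shifts its $L^2$-Betti numbers up by one degree. So for every $n\ge2$ there is a group of type FP over $\mathbb Q$ with irrational $b_n^{(2)}$.

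Kropholler's theorem [K], as sharpened by Leary and Nucinkis [LN], bounds the orders of the finite subgroups of a group which has rational dimension $n$ and is of type $\mathrm{FP}_n$ over $\mathbb Z$. The group $\Gamma$ used above has rational dimension at most two and contains an infinite locally finite group. It is therefore not finitely presented, and neither is $\Pi$, which retracts onto it. In particular, the hypothesis over $\mathbb Z$ in that theorem cannot be replaced by the same hypothesis over $\mathbb Q$.

Our construction leaves the following questions open.

- Is there a finite complex whose *universal* covering is rationally acyclic and has an irrational $L^2$-Betti number?
- Can the finite complex $W/\Pi$ be replaced by a closed manifold?
- Is there an example of rational dimension two? Its first $L^2$-Betti number would have to be irrational.
- Does every countable group of finite rational cohomological dimension embed into a group of type FP over $\mathbb Q$?
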